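\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\osc}{osc}
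\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[A stable law for the polymer overlap]{A $4/3$-stable law for the replica overlap of the continuum directed polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the limit law of the overlap of two paths drawn from one Gibbs measure of the stationary continuum directed polymer in dimension $1+1$. The fluctuations have order $T^{3/4}$ and are totally skewed $4/3$-stable. For space-time white noise, this gives a negative answer to the question of Gu and Komorowski whether this overlap is asymptotically Gaussian. The main step is the droplet law predicted by Fisher and Huse: two replicas avoid each other for a time $u$ with probability asymptotic to $\kappa u^{-1/3}$.

\medskip
\noindent\textsc{Keywords:} directed polymer, KPZ equation, replica overlap, droplets, stable law.
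\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main result}
Let $\xi$ be a space-time white noise on $\R_+\times\R$, and let $Z(s,x;t,y)$ be the fundamental solution of $\partial_tZ=\frac12\partial_y^2Z+Z\xi$. Let $g_T$ be a two-sided standard Brownian motion independent of $\xi$. We write $\EE$ for the expectation over the disorder $(\xi,g_T)$. The stationary continuum directed polymer \cite{AKQ,BQS} is the random measure $\hat\Pb_T$ on continuous paths with $B_0=0$ under which, for $0<t_1<\dots<t_k=T$, the vector $(B_{t_1},\dots,B_{t_k})$ has density proportional to
\[
Z(0,0;t_1,x_1)\cdots Z(t_{k-1},x_{k-1};T,x_k)\,e^{g_T(x_k)}.
\]
Fix an even, continuous, compactly supported function $R\ge0$, not identically zero. The overlap of two replicas $B^1,B^2$ is
\begin{equation}\label{e.O}
\sO_T=\int_0^T\hat\E_T^{\otimes2}\big[R(B^1_t-B^2_t)\big]\,dt .
\end{equation}
We will see that $\EE\sO_T/T$ converges to
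\[
q=\EE\,\frac{\iint R(x-y)e^{-\B(x)-\B(y)}\,dx\,dy}{\big(\int e^{-\B(x)}dx\big)^2}>0,
\]
where $\B$ is $\sqrt2$ times a two-sided three-dimensional Bessel process.

\begin{theorem}\label{t.main}
As $T\to\infty$,
\[
\frac{\sO_T-\EE\sO_T}{T^{3/4}}\Rightarrow Y,\qquad \EE e^{i\lambda Y}=\exp\big\{c_*(i\lambda q)^{4/3}\big\}.
\]
Here the power is the principal one, $c_*=2^{1/3}\,\Gamma(\frac23)\,\mathrm B(\frac43,\frac43)\,\kappa$, and $\kappa$ is the constant of Theorem~\ref{t.drop}. Thus $Y$ is a centered, nondegenerate $4/3$-stable variable whose L\'evy measure is carried by $(-\infty,0)$.
\end{theorem}

The jumps come from long excursions of one replica away from the other, which we call droplets. For $s<t\le T$ let
\[
\tau(s,t)=\EE\,\hat\Pb_T^{\otimes2}\big(B^1_v\ne B^2_v\text{ for all }v\in[s,t]\big).
\]
This number does not depend on $T$.

\begin{theorem}\label{t.drop}
There is $\kappa\in(0,\infty)$ such that $u^{1/3}\tau(s,s+u)\to\kappa$ as $u\to\infty$ and $s/u\to\infty$.
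\end{theorem}

These two theorems rely on the solvability of the white noise model. For spatially smooth noise we prove less, but in every dimension. Consider the polymer of \cite{GK} in $\R^d$ at inverse temperature $\beta>0$. Its endpoint is free, and its noise is a white noise convolved in space with a nonnegative $\phi\in C_c^\infty(\R^d)$. Define $\sO_T$ by \eqref{e.O}, with $R$ the spatial covariance of the noise.

\begin{theorem}\label{t.smooth}
For this model there are $c,C>0$ such that, for $T\geq2$,
\[
\EE|\sO_T-\EE\sO_T|\ge c\sqrt{\frac{\log T}{T}}\;\EE\sO_T-C\sqrt T .
\]
In particular, if $\EE\sO_T$ grows linearly, then $(\sO_T-\EE\sO_T)/\sqrt T$ is unbounded in $L^1$.
\end{theorem}

\subsection{Motivation}
There are two reasons to study $\sO_T$.

(i) Gu and Komorowski \cite{GK} proved a central limit theorem, on the scale $\sqrt T$, for a variant of \eqref{e.O} in which the integrand at time $t$ is averaged under the polymer measure of length $t$. That variant is the bracket of a martingale. The overlap \eqref{e.O} is taken under a single Gibbs measure, and it is the one that describes localization of the whole path. They asked whether it is also Gaussian, and they mentioned the white noise model as another natural setting. Theorem~\ref{t.main} shows that there both the exponent and the law are different.

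At one fixed time, localization of the continuum polymer is well understood. Das and Zhu \cite{DZ} identified the limiting density $e^{-\B}/\int e^{-\B}$, and Dunlap, Gu and Li \cite{DGL} found that the localization length has a heavy tail. Overlaps between different environments or temperatures are studied in \cite{GH,GGH}. We know of no earlier limit law for the fluctuations of \eqref{e.O}.

(ii) In the droplet theory of Fisher and Huse \cite{FH} (see also \cite{Me,HF,MG}), a detour of duration $u$ changes the free energy by order $u^{1/3}$. It is therefore thermally active with probability of order $u^{-1/3}$. Theorem~\ref{t.drop} proves this with exact asymptotics. It differs from the problem of two replicas with fixed adjacent endpoints, for which De Luca and Le Doussal \cite{DLD} computed a non-crossing probability of order $u^{-1}$.

Droplet theory also explains Theorem~\ref{t.main}. There are about $Tu^{-4/3}$ active droplets of duration $u$, so the longest has duration about $T^{3/4}$. If its two branches have Gibbs weights $p$ and $1-p$, it lowers the overlap by $2p(1-p)qu$. The work is to show that these rare events are asymptotically independent and that nothing else contributes.

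The proof has three ingredients. The first is a quantitative form of the Ghirlanda--Guerra identities \cite{GG}, which controls the overlap by droplets. The second is an upper bound for long, narrow droplets. It combines Harris' inequality with duality and comparison with stationary solutions, two tools used for coalescence in lattice models \cite{BBS,SS,RSS}. The third is a local limit around the polymer, modeled on the theorem of Dauvergne, Sarkar and Vir\'ag for geodesics \cite{DSV}.

In Section~\ref{s.proof} we prove Theorem~\ref{t.main}, assuming three estimates on droplets, and we prove Theorem~\ref{t.smooth}. The estimates are established in Sections~\ref{s.upper} and~\ref{s.law}. Section~\ref{s.disc} lists what remains open.

\section{Proof of the main result}\label{s.proof}

\subsection{Replicas}
Put
\[
h_t(x)=\log Z(0,0;t,x),\qquad g_t(x)=\log\int Z(t,x;T,y)e^{g_T(y)}dy .
\]
The quenched density of $B_t$ is $\rho_t\propto e^{h_t+g_t}$. Up to an additive constant, which never matters, $g_t$ is a two-sided Brownian motion \cite{BG}, independent of $\xi$ on $[0,t]$. So the law of the model up to time $t$ does not depend on the horizon, and we take the horizon as large as we need.

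We use the following facts from \cite{AKQ,AJRS}. The field $Z$ is positive and continuous. The ratio $Z(s,x;t,y')/Z(s,x;t,y)$ increases in $x$ when $y<y'$ (total positivity). Divided by the heat kernel, $Z$ is invariant in law under translations, reflections and shears. Given the disorder, the polymer is a continuous strong Markov process in both directions of time. The polymer on $[0,t]$ conditioned on $B_t=y$ is called the \emph{backward path} from $(t,y)$. Its law depends only on $\xi$ on $[0,t]$ and increases stochastically with $y$.

Let $B=B^1,B^2,\dots$ be replicas. Write $\la\cdot\ra$ for the quenched average, $\E=\EE\la\cdot\ra$, and $\Pb$ for the corresponding probability. Set $X^{ij}=B^j-B^i$ and
\[
R_{ij}(I)=\int_IR(X^{ij}_t)\,dt,\qquad \bar R_{ij}=R_{ij}-\E R_{ij},\qquad q_t=\E R(X^{12}_t).
\]
Let $\N^{ij}(I)$ be the event that $B^i$ and $B^j$ do not meet during $I$. Superscripts $12$ are omitted, so $\tau(s,t)=\Pb(\N[s,t])$. By the strong Markov property, if two paths meet during $I$, we may \emph{exchange} their futures after the first meeting, or their pasts before the last one, without changing the quenched law.

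Let $\F^n_t$ be generated by $\xi$ and $B^1,\dots,B^n$ on $[0,t]$, together with independent randomness used to sample auxiliary backward paths. Put $\F_t=\F^1_t$. We write $\|\cdot\|_p$ for the norm in $L^p(\Pb)$. Constants $C$ may depend on $R$.

\begin{lemma}\label{l.GG}
Let $I=[c,c+b]$, and let $F$ be a function of $B^1,\dots,B^n$ and of $\xi$ on $[0,c]$. Then
\[
\Big|\E\Big[F\Big(\sum_{j=2}^n\bar R_{1j}(I)-n\bar R_{1,n+1}(I)\Big)\Big]\Big|\le\|R\|_{L^2(\R)}\sqrt b\,\|F\|_2 .
\]
\end{lemma}

\begin{proof}
By density we may take $F$ to be a bounded continuous function of finitely many coordinates. We first mollify the noise in space and cut time into $N$ slabs. The path becomes a Gaussian random walk $x=(x_1,\dots,x_N)$ with density $p(x)\propto e^{-|x|_*^2/2}$, where $|\cdot|_*$ is a Euclidean norm. It is weighted by $\exp\{\sum_k\omega_k(x_k)+g(x_N)\}$, where $\omega_k$ is the mollified noise integrated over slab $k$ and $g$ is the terminal Brownian motion. Let
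\[
H=\sum_{\text{slabs }k\subset I}\int_{\text{slab }k}(R*\xi)(t,x_k)\,dt .
\]
We claim that, under the joint law of the disorder and the path,
\begin{equation}\label{e.BL}
\Var H\le\|R\|_{L^2(\R)}^2\,b .
\end{equation}

Let $\xi'$ be $\xi$ translated by $x_k$ on slab $k$, so that $\omega'_k=\omega_k(x_k+\cdot)$. Let $g'=g(x_N+\cdot)-g(x_N)$. For fixed $x$, this map preserves the Gaussian law of the disorder. With respect to that law times $dx$, the triple $(\xi',g',x)$ therefore has density
\[
e^{\sum_k\omega'_k(0)}\Big/\int\exp\Big\{-(x,z)_*-\tfrac12|z|_*^2+\sum_k\omega'_k(z_k)+g'(z_N)\Big\}dz .
\]
By H\"older's inequality this is jointly log-concave in $(\xi',g',x)$. Now $H$ is a linear functional of $\xi'$, with Gaussian variance $\|R\|_{L^2(\R)}^2b$. By Pr\'ekopa's theorem its law has a log-concave density with respect to that Gaussian law. The Brascamp--Lieb inequality \cite{BL} gives \eqref{e.BL}.

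Evaluate $H$ on $B^1$. Gaussian integration by parts shows that $\E[F(H-\E H)]$ is the expectation in the statement, with $R$ mollified and time integrals replaced by Riemann sums. Apply Cauchy--Schwarz and \eqref{e.BL}. Finally refine the slabs and then remove the mollification. The partition functions, and hence the finite-dimensional distributions of the replicas, converge \cite{BC}.
\end{proof}

We also integrate by parts at a single time. Given $\xi$ on $[0,t]$, the Brownian motion $g_t$ and the points $B^1_t,\dots,B^n_t$ have joint density $\prod_j\rho_t(x_j)$ with respect to Wiener measure times Lebesgue measure. Let $\Phi$ be bounded and $\F^n_t$-measurable. Let $\psi$ be an $\F^n_t$-measurable function, smooth or piecewise linear, with $\psi'$ compactly supported. Then
\begin{equation}\label{e.IBP}
\E\Big[\Phi\Big(\sum_{j=1}^n\psi(B^j_t)-n\psi(B^{n+1}_t)\Big)\Big]=\E\Big[\Phi\int\psi'\,dg_t\Big].
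\end{equation}
Put $\chi_r(x)=\min(|x|/r,1)$. Taking $n=1$ and $\psi=\chi_r(\cdot-B_t)$ gives
\begin{equation}\label{e.chi}
\E[\Phi\,\chi_r(X_t)]=r^{-1}\,\E\big[\Phi\,\big(2g_t(B_t)-g_t(B_t+r)-g_t(B_t-r)\big)\big].
\end{equation}

\subsection{Three estimates on droplets}
Let $M_{t,r}$ be the oscillation of $g_t$ on $[B_t-r,B_t+r]$. The following bounds are proved in Section~\ref{s.upper}.

\begin{proposition}\label{p.upper}
For all $t,r,u,p\ge1$,
\begin{align}
\|M_{t,r}\|_p&\le C_p\sqrt r,\label{e.osc}\\
\Pb\big(\N[t,t+u],\,|X_t|\le r\big)&\le C\,r^{1/4}u^{-1/2}.\label{e.narrow}
\end{align}
\end{proposition}

Let $\Phi\in[0,1]$ be $\F_t$-measurable. By \eqref{e.chi}, \eqref{e.osc} and the subadditivity of $\chi_r$, for all $i,j$,
\begin{equation}\label{e.cont}
\E[\Phi\,\chi_r(X^{ij}_t)]\le C\|\Phi\|_2\,r^{-1/2}.
\end{equation}
Combining this with \eqref{e.narrow} at $r=\delta u^{2/3}\ge1$ gives
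\begin{equation}\label{e.cont2}
\E\big[\Phi;\,\N^{ij}[t,t+u]\big]\le C\big(\|\Phi\|_2\,\delta^{-1/2}+\delta^{1/4}\big)u^{-1/3}.
\end{equation}
In words, an unlikely event in the past of one replica stays unlikely when we condition on a droplet. In particular,
\begin{equation}\label{e.tau}
\tau(s,t)\le C(t-s)^{-1/3}\qquad\text{for all }0\le s<t .
\end{equation}

The next two results are proved in Section~\ref{s.law}. In both, $u\to\infty$, $s/u\to\infty$ and $t=s+u$.

\begin{proposition}\label{p.local}
We have $q_t\to q$, and $u^{-2/3}(B_t-B_s)$ is tight. If $B^\pm$ are backward paths from $(t,B_t\pm\eta u^{2/3})$, then $u^{-2/3}(B^\pm_s-B_s)\to0$ in probability as $u\to\infty$ and then $\eta\to0$.
\end{proposition}

\begin{theorem}\label{t.mix}
There is $\kappa\in(0,\infty)$ with the following property. Suppose that either $f\equiv1$, or $|f|\le1$, $f$ is $\F_c$-measurable and $c+u^{9/8}\le s\le u^2$. Then
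\[
u^{1/3}\,\E\big[f;\,\N[s,t]\big]-\kappa\,\E f\to0 .
\]
\end{theorem}

The case $f\equiv1$ is Theorem~\ref{t.drop}. Limits of this kind hold along arbitrary sequences of the parameters, so they are uniform.

\subsection{From the overlap to droplets}

\begin{lemma}\label{l.var}
Let $I=[c,c+b]$ with $b\ge1$, and let $f$ be $\F_c$-measurable with $|f|\le1$. Then
\[
\E\bar R_{12}(I)^2\le Cb^{5/3},\qquad \big|\E\big[f\la\bar R_{12}(I)\ra\big]\big|\le Cb^{2/3}.
\]
\end{lemma}

\begin{proof}
Drop $I$ from the notation, and let $V=\E\bar R_{12}^2$ and $V'=\E\bar R_{12}\bar R_{13}$. Lemma~\ref{l.GG} gives $|V-2V'|\le C\sqrt{bV}$. Exchanging $B^2$ and $B^3$ when they meet between times $s$ and $t$,
\[
V-V'=\iint_{I^2}\E\big[R(X^{12}_s)\big(R(X^{12}_t)-R(X^{13}_t)\big)\big]ds\,dt\le C\iint_{s<t}\tau(s,t)\,ds\,dt\le Cb^{5/3}.
\]
Since $V=2(V-V')-(V-2V')$, the first bound follows.

The second expectation equals $\E[f\bar R_{23}]$. Exchanging the futures of $B^1$ and $B^3$ shows that it is within $C\int_I\tau(c,t)\,dt\le Cb^{2/3}$ of $\E[f\bar R_{12}]$. The latter is $O(\sqrt b)$ by Lemma~\ref{l.GG} with $n=1$.
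\end{proof}

For $I=[c,c+b]$ and an integer $m$, put
\[
w=b/m,\qquad r=w^{2/3},\qquad \D=\int_I\chi_r(X_t)\,dt .
\]
Thus $\D$ is essentially the time that two replicas spend far apart.

\begin{lemma}\label{l.L2}
As $b,c\to\infty$ with $m$ fixed, $\limsup b^{-5/3}\,\E\big(\bar R_{12}(I)+q\D\big)^2\le Cm^{-1/6}$.
\end{lemma}

\begin{proof}
Cut $I$ into intervals $J_1,\dots,J_m$ of length $w$. Then $\bar R_{12}(I)+q\D=\sum_i D_i$, where
\[
D_i=\bar R_{12}(J_i)+q\int_{J_i}\chi_r(X_s)\,ds=\int_{J_i}\varphi(X_s)\,ds+o(w),\qquad\varphi=R-q(1-\chi_r).
\]
For large $b$, the bounded function $\varphi$ is supported in $[-r,r]$. By Lemma~\ref{l.var} and \eqref{e.cont}, $\E D_i^2\le Cw^{5/3}$. So the terms $\E D_iD_k$ with $|i-k|\le2$ sum to at most $Cmw^{5/3}$.

Let $k\ge i+3$. Lemma~\ref{l.GG} with $n=2$ and $F=D_i$ gives
\[
\E[D_i\bar R_{12}(J_k)]=2\,\E\big[D_i\big(R_{12}(J_k)-R_{13}(J_k)\big)\big]+O(w^{4/3}).
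\]
By an exchange of $B^2$ and $B^3$, the first term on the right is bounded in absolute value by $Cw\,\E[|D_i|;\N^{23}(J_{k-1})]$. Hence $|\E D_iD_k|$ is at most $O(w^{4/3})$ plus $Cw$ times an average of quantities $\E[|D_i|U]$. Here either $U=\one_{\N^{23}(J_{k-1})}$ and $t$ is the left endpoint of $J_{k-1}$, or $U=\chi_r(X_t)$ and $t\in J_k$. In both cases $U$ depends on the replicas after time $t$, and $\E U=O(b^{-1/3})$. By \eqref{e.cont} and \eqref{e.cont2},
\begin{equation}\label{e.U}
\E[\Phi U]=o(b^{-1/3})\quad\text{if $\Phi$ is bounded, $\F_t$-measurable and tends to $0$ in probability.}
\end{equation}

Let $B'$ be an auxiliary backward path from $(t,B^1_t)$. On $[0,t]$, the pair $(B',B^2)$ has the law of two replicas. Let $A$ be the event that they meet between the end of $J_i$ and $t$. Then $\Pb(A)\to1$, so on $J_i$ the laws of $(B^1,B')$ and $(B^1,B^2)$ are $o(1)$ apart in total variation. Consequently
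\[
\Phi_1=\frac1w\Big|\int_{J_i}\varphi(B'_s-B^1_s)\,ds\Big|\quad\text{and}\quad\Phi_2=\frac1w\int_{J_i}\one_{\{|B'_s-B^1_s|>r\}}\,ds
\]
tend to $0$ in probability.

Exchanging the pasts of $B'$ and $B^2$ does not change $U$. So the contribution of $A$ to $\E[|\int_{J_i}\varphi(X_s)ds|\,U]$ is at most $w\,\E[\Phi_1U]$. On $A^c$ we use
\[
|\varphi(X_s)|\le C\one_{\{|B'_s-B^1_s|>r\}}+C\one_{\{|B'_s-B^2_s|\le2r\}}.
\]
On $A^c$, moreover, either $B'$ and $B^2$ last meet before $t$ in $J_i$, or they do not meet during $[s,t]$. With \eqref{e.U} we obtain
\[
\E[|D_i|U]\le o(b^{2/3})+Cw\,\Pb(\text{the last meeting before $t$ is in }J_i)+C\int_{J_i}\Pb\big(\N[s,t],|X_s|\le2r\big)ds .
\]
Sum over $i\le k-3$. The middle probabilities add up to at most $\Pb(\N(J_{k-2}))\le Cw^{-1/3}$. By \eqref{e.narrow}, the integrals add up to at most $Cr^{1/4}b^{1/2}$. Multiplying by $w$ and summing over $k$ gives $C(m^{-2/3}+m^{-1/6})b^{5/3}$.
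\end{proof}

From now on $\ell=T^{3/4}$. Put $\varpi(p)=2p(1-p)$ and $\mu_k=\int_0^1\varpi^{k-1}dp$.

\begin{lemma}\label{l.mom}
Fix $K>0$ and $k\ge2$. Let $I=[c,c+b]\subset[T^{7/8},T]$ with $b/\ell\to K$. Let $f$ be $\F_{c'}$-measurable, where $c'\le c-T^{7/8}$ and $|f|\le1$. Then, as $T\to\infty$ and then $m\to\infty$,
\[
\ell^{1/3}\,\E\big[f\,(\la\D\ra/\ell)^k\big]-\E f\cdot\kappa\,\mu_k\,k(k-1)\int_0^K(K-\sigma)\sigma^{k-7/3}d\sigma\to0 .
\]
\end{lemma}

\begin{proof}
Take times $s=t_1<\dots<t_k=t$ in $I$ whose positions are fixed on the scale $\ell$. In the first three steps $m$ is fixed, so $r^{-1/2}\asymp\ell^{-1/3}$. We write $\approx$ for equality up to $o(\ell^{-1/3})$.

Represent $\prod_j\la\chi_r(X_{t_j})\ra$ by $k$ pairs of replicas, with the pair $(1,2)$ used at time $t$. The factor $f$ is carried by one more replica. By an exchange, we may move it to $B^1$ at a cost $2\tau(c',c)\approx0$.

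\emph{Step 1: a P\'olya urn.} By \eqref{e.cont}, restricting to $\{|X_t|>\delta r\}$ costs $C\delta^{1/2}r^{-1/2}$, so we work on this event. Let $r_0=r^{3/4}$. For $a=1,2$, let $\psi_a$ be the trapezoid equal to $1$ within $r_0$ of $B^a_t$ and to $0$ beyond $2r_0$. Use $\psi_a$ in \eqref{e.IBP}, with $|\Phi|\le\one_{\{|X_t|>\delta r\}}$. By Cauchy--Schwarz, \eqref{e.osc} and \eqref{e.cont}, the right side is $O(r_0^{-1/2}r^{-1/4})\approx0$.

Take first $n=2$, $\Phi=\one_{\{|X_t|>\delta r\}}$, and trapezoids of half the size. This gives $\E[\Phi(\psi_1+\psi_2)(B^3_t)]\approx\E\Phi$. So, outside an event of probability $\approx0$, every other replica is within $r_0$ of $B^1_t$ or of $B^2_t$. This splits the replicas into two clusters.

If $n_a$ of the first $n$ replicas are in cluster $a$, then \eqref{e.IBP} reads
\[
\E[\Phi;\,B^{n+1}\text{ is in cluster }a]\approx\E[\Phi\,n_a/n].
\]
By induction the labels follow a P\'olya urn, independently of $\F^2_t$. The urn starts with one ball of each color, so it splits all of the other $k-1$ pairs with probability $\mu_k$.

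\emph{Step 2: clusters stay together.} On $[0,t]$, a replica in cluster $a$ is stochastically between the backward paths from $B^a_t\pm\eta\ell^{2/3}$, for any fixed $\eta>0$. Apply Proposition~\ref{p.local} and \eqref{e.cont} to the replica $a$. They show that, outside an event of probability $\approx0$, every member of its cluster is within $o(r)$ of it at each time $t_j$. Letting $\delta\to0$,
\begin{equation}\label{e.urn}
\E\Big[f\prod_j\la\chi_r(X_{t_j})\ra\Big]\approx\mu_k\,\E\Big[f\prod_j\chi_r(X_{t_j})\Big].
\end{equation}

\emph{Step 3: there is only one droplet.} An exchange of pasts gives
\[
\E\big[\chi_r(X_s)\chi_r(X_t);\,\N[s,t]^c\big]=4\,\E\big[\chi_r(X_s)\chi_r(X_t);\,X_s<0<X_t\big].
\]
Let $B'$ be an auxiliary backward path from $(t,B^1_t)$. When $X_t>0$, $B^2_s$ stochastically dominates $B'_s$. So the right side is at most $4\E[\chi_r(B^1_s-B'_s)\chi_r(X_t)]$. As in the proof of Lemma~\ref{l.L2}, $\chi_r(B^1_s-B'_s)\to0$ in probability, and \eqref{e.cont} shows that this expectation is $\approx0$. We may therefore insert $\one_{\N[s,t]}$ on the right side of \eqref{e.urn}.

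\emph{Step 4: the droplet is wide.} For $j<k$, \eqref{e.narrow} gives $\Pb(\N[s,t],|X_{t_j}|\le r)=O(m^{-1/6}\ell^{-1/3})$. For $j=k$,
\[
\Pb(\N[s,t],|X_t|\le r)\le\tau(s,t)-\tau(s,t+\eps\ell)+Cr^{1/4}(\eps\ell)^{-1/2}.
\]
By Theorem~\ref{t.drop}, this is $o(\ell^{-1/3})$ as $T\to\infty$, $m\to\infty$ and $\eps\to0$, in that order. Theorem~\ref{t.mix} now shows that $\ell^{1/3}$ times \eqref{e.urn} is asymptotically $\mu_k\kappa\sigma^{-1/3}\E f$, where $\sigma=(t-s)/\ell$.

It remains to integrate over the times. For fixed $m$, the normalized integrand is bounded by \eqref{e.cont}. By Step 3 and \eqref{e.tau}, its upper limit in $T$ is at most $C\sigma^{-1/3}$, uniformly in $m$. So dominated convergence applies in both limits. The intermediate times contribute the factor $k!\,\sigma^{k-2}/(k-2)!$.
\end{proof}

\subsection{Proofs of Theorems \ref{t.main} and \ref{t.smooth}}

\begin{proof}[Proof of Theorem~\ref{t.main}]
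Fix $\lambda\neq0$ and $K\ge1$. Let $n=\lfloor T^{1/4}/K\rfloor$, $b=T/n$ and $I_j=[jb,(j+1)b]$. Note that $b/\ell\to K$, that $1/n\sim K\ell^{-1/3}$, and that $nb^{2/3}/\ell\to K^{-1/3}$.

Put $Y_j=\la\bar R_{12}(I_j)\ra$, so that $\sO_T-\EE\sO_T=\sum_{j<n}Y_j$. Define $A_j$ in the same way and with the same centering, but with the two replicas replaced by independent backward paths from $((j+1)b,B_{(j+1)b})$. Then $A_j$ is $\F_{(j+1)b}$-measurable. By an exchange,
\begin{equation}\label{e.adapt}
\E|A_j-Y_j|\le C\int_{I_j}\tau(t,(j+1)b)\,dt\le Cb^{2/3}.
\end{equation}

Let $S_j=\ell^{-1}\sum_{i<j}A_i$ and $\Psi(y)=e^{i\lambda y}-1-i\lambda y$. For $\F_{jb}$-measurable $f$ with $|f|\le1$, \eqref{e.adapt} and Lemma~\ref{l.var} give
\begin{equation}\label{e.step}
\E\big[f(e^{i\lambda A_j/\ell}-1)\big]=\E[f\,\Psi(Y_j/\ell)]+O\big(|\lambda|K^{-1/3}/n\big).
\end{equation}
By Lemma~\ref{l.var} again, the right side is $O(1/n)$ for fixed $K$ and $\lambda$. Summing such bounds, we get $\E e^{i\lambda(S_j-S_{j'})}\to1$ whenever $j-j'=o(n)$. This holds for every $\lambda$, so $S_j-S_{j'}\to0$ in probability.

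Let $f_j=e^{i\lambda S_j}$ and $j_0=\lceil T^{7/8}/b\rceil=o(n)$. For $j\ge j_0$ we evaluate $n\,\E[f_j\Psi(Y_j/\ell)]$ in three steps.

First, $|\Psi(y)-\Psi(y')|\le\lambda^2|y-y'|(|y|+|y'|)$. By Lemmas~\ref{l.var} and~\ref{l.L2} and Jensen's inequality, we may replace $Y_j$ by $-q\la\D\ra$. The error vanishes as $T\to\infty$ and then $m\to\infty$.

Second, $|\Psi(-q\la\D\ra/\ell)|=O(\la\D\ra/\ell)$ and $\|f_j-f_{j-j_0}\|_2\to0$. So by \eqref{e.cont} we may replace $f_j$ by $f_{j-j_0}$.

Third, we expand $\Psi$ in its power series and apply Lemma~\ref{l.mom} to each term. This is allowed because $\D\le b$ and $n\,\E(\la\D\ra/\ell)^2$ is bounded. The result is $n\,\E[f_j\Psi(Y_j/\ell)]=\Psi_K\,\E f_j+o(1)$, uniformly in $j\ge j_0$, where
\[
\Psi_K=\kappa\,(i\lambda q)^2\int_0^1\varpi\int_0^K\Big(1-\frac\sigma K\Big)e^{-i\lambda q\varpi\sigma}\sigma^{-1/3}\,d\sigma\,dp .
\]
The inner integral is $O(|\lambda q\varpi|^{-2/3})$ uniformly in $K$, and it tends to $\Gamma(\frac23)(i\lambda q\varpi)^{-2/3}$ as $K\to\infty$. Since $\int_0^1\varpi^{1/3}dp=2^{1/3}\mathrm B(\frac43,\frac43)$, we get $\Psi_K\to c_*(i\lambda q)^{4/3}$.

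For $j\geq j_0$, equation \eqref{e.step} now reads
\[
\E f_{j+1}-\E f_j=n^{-1}\big(\Psi_K\,\E f_j+O(K^{-1/3})+o(1)\big),
\]
and $\E f_{j_0}\to1$. Hence $\limsup_T|\E e^{i\lambda S_n}-e^{\Psi_K}|=O(K^{-1/3})$. By \eqref{e.adapt}, $S_n$ is within $O(K^{-1/3})$ of $(\sO_T-\EE\sO_T)/\ell$ in $L^1$. Let $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.smooth}]
Let $F$ be the logarithm of the partition function, and let $H$ be the integral of the smooth noise along the path. The proof of \eqref{e.BL} applies in $\R^d$, with $g=0$, and gives $\Var H\le R(0)T$. Put $\bar\sO=\sO_T-\EE\sO_T$. For a bounded Lipschitz function $G$, integration by parts gives
\[
\E[G(F)(H-\E H)]=\beta\,\EE[G'(F)\sO_T]-\beta\,\EE[G(F)\bar\sO].
\]
By \cite{GK}, we can choose $\sigma=C\sqrt{T/\log T}\ge1$ with $\Var F\le\sigma^2$. Let $G(x)$ be $(x-\EE F)/2\sigma$, truncated to $[-1,1]$. Then $0\le G'\le1/2$, and $\EE G'(F)\ge3/(8\sigma)$ by Chebyshev's inequality. Therefore
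\[
\frac{3}{8\sigma}\,\EE\sO_T\le\beta^{-1}\sqrt{R(0)T}+\frac32\,\EE|\bar\sO| .\qedhere
\]
\end{proof}

\section{Long droplets are wide}\label{s.upper}

This section proves Proposition~\ref{p.upper}. For $u\ge1$ define the rescaled sheet
\[
\cS_u(x,y)=u^{-1/3}\big(\log Z(0,u^{2/3}x;u,u^{2/3}y)+u/24\big).
\]
The field $\cS_u(x,y)+(x-y)^2/2$ is stationary. The supremum of its absolute value over a unit interval in one variable has all moments bounded, uniformly in $u$ \cite{CGH}. Total positivity bounds the field on a unit square by its values on the sides. A union bound over squares gives
\begin{equation}\label{e.sheet}
\big|\cS_u(x,y)+\tfrac12(x-y)^2\big|\le\mathcal C_u\,(1+|x|+|y|)^{1/10},\qquad\sup_{u\ge1}\EE\,\mathcal C_u^p<\infty\ \text{ for all }p .
\end{equation}
Since the terminal condition is Brownian, it follows that
\begin{equation}\label{e.exit}
\Pb(|B_u|>\Lambda u^{2/3})\le C_p\Lambda^{-p}\qquad\text{for all }u,\Lambda,p\geq1 .
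\end{equation}

\subsection{Comparison with stationary solutions}

\begin{lemma}\label{l.ballot}
Let $\zeta$ be a standard Brownian motion, and let $A_L=\int_0^Le^{\sqrt2\zeta(x)-\theta x}dx$. For $\theta,M\ge0$ and $L\ge1$,
\[
\PP(A_L\le e^M)\le C(1+M)(\theta+L^{-1/2}).
\]
\end{lemma}

\begin{proof}
By time reversal, $\log A_x$ has the law of $U_x$, where $dU=\sqrt2\,d\zeta+(e^{-U}-\theta)dx$ and $U_0=-\infty$. Define $F$ by $F(-\infty)=0$, $F'(y)=e^y$ for $y\le0$, and $F'(y)=1+\min(y,M)$ for $y\ge0$. Then
\[
F''+(e^{-y}-\theta)F'\ge\one_{\{y\le M\}}-\theta(1+M).
\]
The probability $\PP(U_x\le M)$ decreases in $x$. So It\^o's formula gives
\[
L\,\PP(A_L\le e^M)\le\EE F(U_L)+\theta(1+M)L .
\]
Finally, $\EE F(U_L)\le(1+M)(1+\EE U_L^+)\le C(1+M)\sqrt L$.
\end{proof}

Let $\zeta$ now be a two-sided Brownian motion independent of $\xi$. For an interval $J$ put
\[
Q_a(J)=\frac{\int_JZ(0,a;u,x)e^{\zeta(x)}dx}{\int_\R Z(0,a;u,x)e^{\zeta(x)}dx}.
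\]
We write $\EE_J$ for conditional expectation given the increments of $\zeta$ on $J$, and $M_J$ for the oscillation of $\zeta$ on $J$.

\begin{lemma}\label{l.sand}
Let $u,\Lambda\ge1$, $L=\Lambda u^{2/3}$ and $\theta=8\Lambda u^{-1/3}$. There is an event $E$, independent of $\zeta$, with $\PP(E^c)\le C_p\Lambda^{-p}$ for all $p$, such that every interval $J\subset[-L,L]$ of length $r$ satisfies
\[
\EE_J\Big[\one_E\sup_{|a|\le L}Q_a(J)\Big]\le C\theta^2\big(1+r+\theta^2r^2+M_J^2\big).
\]
\end{lemma}

\begin{proof}
Let $Y^\pm$ be independent Brownian motions with drifts $\pm\theta$, and set
\[
H^-=Y^-,\qquad H^+(x)=Y^-(x)+\log\int_{-\infty}^xe^{Y^+-Y^-}.
\]
By \cite[Theorem 1.1]{GRSS}, $H^+$ is a Brownian motion with drift $\theta$, and the joint law of the increments of $(H^-,H^+)$ is invariant under the KPZ equation. The formula shows that the increments of $H^+$ to the left of any point are independent of those of $H^-$ to its right.

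Start the equation from an independent copy $H^\pm_0$ of this pair, and let $H^\pm$ now denote the solutions at time $u$. Let $P^\pm_x(da)\propto e^{H^\pm_0(a)}Z(0,a;u,x)\,da$ be probability measures, and define
\[
E=\big\{P^+_{-2L}([L,\infty))\ge\tfrac12,\ \ P^-_{2L}((-\infty,-L])\ge\tfrac12\big\}.
\]
By shear invariance, under $\EE P_x^\pm$ the variable $a-x\mp\theta u$ has the law of $B_u$. Since $\theta u=8L$, \eqref{e.exit} gives the bound on $\PP(E^c)$.

We have
\[
e^{H^\pm(x')-H^\pm(x)}=\int P^\pm_x(da)\,\frac{Z(0,a;u,x')}{Z(0,a;u,x)},
\]
and the same identity with $x$ and $x'$ interchanged. So on $E$, total positivity gives, for $|a|\le L$ and $-2L\le x<x'\le2L$,
\[
H^-(x')-H^-(x)-\log2\le\log\frac{Z(0,a;u,x')}{Z(0,a;u,x)}\le H^+(x')-H^+(x)+\log2 .
\]

In the denominator of $Q_a(J)$, keep only the two intervals of length $L$ adjacent to $J$. On $E$ we get
\[
Q_a(J)\le\sum_\pm\min\Big(1,\frac{e^{D_\pm}}{A+A'}\Big),\qquad D_\pm=2\big(\osc_JH^\pm+M_J+\log(1+r)+C\big).
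\]
Here $A$ is the exponential functional of $\zeta+H^+$ to the left of $J$, and $A'$ is that of $\zeta+H^-$ to the right of $J$. Both have the law of $A_L$ in Lemma~\ref{l.ballot}. For either sign, $A$, $A'$ and $D_\pm$ are independent under $\EE_J$. Since $L^{-1/2}\le\theta$, each term has conditional expectation at most
\[
\int_0^\infty e^{-y}\,\EE_J\big[\one_{\{A\vee A'\le e^{D_\pm+y}\}}\big]\,dy\le C\theta^2\,\EE_J(1+D_\pm)^2 .
\]
This is the stated bound.
\end{proof}

\begin{proof}[Proof of \eqref{e.osc}]
Let $y\ge4$, and suppose first that $r\le t^{2/3}$. Apply Lemma~\ref{l.sand} with $u=t$, $\zeta=g_t$ and $\Lambda=y$, and note that $Q_0$ is the quenched law of $B_t$. Cover $[-L/2,L/2]$ by $O(L/r)$ intervals of length $r$, and let $J$ run over their threefold enlargements. With \eqref{e.exit},
\[
\Pb(M_{t,r}>y\sqrt r)\le C_py^{-p}+C\frac Lr\,\theta^2\,\EE\big[r+\theta^2r^2+M_J^2;\,M_J>y\sqrt r\big]\le C_py^{-p}+Cy^5e^{-cy^2}.
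\]
If $r>t^{2/3}$, then $|B_t|\le yr$ except with probability $C_py^{-p}$. The oscillation of $g_t$ over some interval of length $2r$ in $[-2yr,2yr]$ exceeds $y\sqrt r$ with probability at most $Cye^{-cy^2}$. This gives the same conclusion.
\end{proof}

\begin{lemma}\label{l.TV}
For $u\geq1$ and any interval $J$ of length $r$,
\[
\EE_J\sup_{a\in\R}Q_a(J)\le Cu^{-1/2}\big(1+r+M_J^2\big)^{3/4}.
\]
\end{lemma}

\begin{proof}
We may assume that $J=[0,r]$ and that $\delta=(1+r+M_J^2)u^{-2/3}$ is small. Take $\Lambda=\delta^{-1/8}$ in Lemma~\ref{l.sand}. The range $|a|\le L$ contributes at most $C(\Lambda^2\delta+\Lambda^4\delta^2+\Lambda^{-6})\le C\delta^{3/4}$.

For $a\ge L$, total positivity gives
\[
Q_a(J)\le\frac{Q_a(J)}{Q_a([L-1,L])}\le\frac{Q_L(J)}{Q_L([L-1,L])} .
\]
By \eqref{e.sheet}, the logarithm of the last ratio is at most
\[
-\tfrac18\Lambda^2u^{1/3}+C(1+\mathcal C_u)\Lambda^{1/10}u^{1/3}+M_J+\sup_{[r,L]}|\zeta-\zeta(r)| .
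\]
Since $M_J\le u^{1/3}$, this is below $-\Lambda^2/16$ except with conditional probability $C\Lambda^{-6}$. The range $a\le-L$ is treated in the same way.
\end{proof}

\subsection{Duality}
Let $P_{s,t}(x,y)$ be the quenched probability that $B_t\le y$ given $B_s=x$. The next lemma is a form of Burke's theorem.

\begin{lemma}\label{l.dual}
Modulo additive constants in the first component,
\[
\Big(g_s,\ \big(P_{s,s+u}(x,y)\big)_{x,y}\Big)\overset{\rm law}=\Big(-\zeta,\ \big(Q_y([x,\infty))\big)_{x,y}\Big).
\]
\end{lemma}

\begin{proof}
We prove an exact identity in the O'Connell--Yor model and pass to the limit. Let $H$ be a two-sided Brownian motion with positive drift, and let $\omega$ be an independent standard one. Put
\[
A(y)=\int_{-\infty}^ye^{H-\omega},\qquad H'=\omega+\log A,\qquad\check\omega=H-\log A .
\]
The increments of $(H',\check\omega)$ have the same law as those of $(H,\omega)$ \cite{OY}. Since $e^{\check\omega-H'}=-(1/A)'$,
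\[
e^{H'(y)}=\int_{-\infty}^ye^{H(x)}e^{\omega(y)-\omega(x)}dx,\qquad e^{-H(x)}=\int_x^\infty e^{-H'(y)}e^{\check\omega(y)-\check\omega(x)}dy .
\]
After normalization, the first integrand defines a polymer step $y\mapsto\mathsf X$, and the second a dual step $x\mapsto\mathsf Y$. For $x\le y$, both $\mathrm P(\mathsf X\le x\mid y)$ and $\mathrm P(\mathsf Y\ge y\mid x)$ equal $A(x)/A(y)$. For $x>y$, both equal $1$.

The relation $\mathrm P(\mathsf X\le x\mid y)=\mathrm P(\mathsf Y\ge y\mid x)$ is preserved when steps are composed. Iterate $N$ times, with independent $\omega_1,\dots,\omega_N$, to obtain a profile $H_N$. Then $H_N,\check\omega_1,\dots,\check\omega_N$ are independent. So the $N$-step dual chain is an O'Connell--Yor polymer with Brownian boundary condition $-H_N$, in an environment independent of $H_N$.

Each side of the $N$-step relation is a ratio of two solutions of the semi-discrete heat equation. The denominator has Brownian data, and the numerator has the same data restricted to a half-line. In the intermediate disorder scaling, the semi-discrete kernel and such solutions converge, in finite-dimensional distributions, to $Z$ and the corresponding solutions of the stochastic heat equation \cite[Section 3]{GRSS}. (The indicator of a half-line can be squeezed between positive continuous functions.) We apply this separately to the polymer and to its dual. Reversing time gives the statement.
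\end{proof}

\begin{proof}[Proof of \eqref{e.narrow}]
Let $x<x'$ and $J=[x,x']$. Take independent paths from $(t,x)$ and $(t,x')$, with positions $\mathsf Y,\mathsf Y'$ at time $t+u$. By an exchange, the quenched probability that they do not meet is the mean of $\sgn(\mathsf Y'-\mathsf Y)$. This is at most $2\sup_y[P_{t,t+u}(x,y)-P_{t,t+u}(x',y)]$.

By Lemma~\ref{l.dual}, the conditional mean of this supremum given $(h_t,g_t)$ is $\Theta_J(-g_t)$, where $\Theta_J(\zeta)=\EE[\sup_yQ_y(J)\mid\zeta]$. Hence
\[
\Pb\big(\N[t,t+u],|X_t|\le r\big)\le4\iint_{0<x'-x\le r}\EE\big[\rho_t(x)\rho_t(x')\,\Theta_{[x,x']}(-g_t)\big]dx\,dx' .
\]
Condition on $h_t$ and on the increments of $g_t$ in $J$. What remains are the independent Brownian motions $g_t(x'+\cdot)-g_t(x')$ and $g_t(x-\cdot)-g_t(x)$. The product $\rho_t(x)\rho_t(x')$ is a decreasing function of them, while $\Theta_J(-g_t)$ is increasing. By Harris' inequality and Lemma~\ref{l.TV}, the right side is therefore at most
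\[
Cu^{-1/2}\,\E\big[(1+|X_t|+M_{t,|X_t|}^2)^{3/4};\,|X_t|\le r\big].
\]

The event $|X_t|\le1$ contributes $O(1)$ to this expectation, by \eqref{e.osc}. The event $r'/2<|X_t|\le r'$ contributes at most $C\E[G\chi_{r'}(X_t)]$, where $G=(r'+M_{t,r'}^2)^{3/4}$. Integrate by parts as in \eqref{e.chi}. Since $G$ depends on $g_t$, there is one more term: the derivative of $G$ in the direction $\chi_{r'}(\cdot-B_t)$, which is at most $CG^{1/3}$. By \eqref{e.osc},
\[
\E[G\chi_{r'}(X_t)]\le C\,\E G^{1/3}+\frac{2}{r'}\,\E[GM_{t,r'}]\le C(r')^{1/4}.
\]
Summing over dyadic $r'\le2r$ completes the proof.
\end{proof}

\section{The droplet law}\label{s.law}

This section proves Proposition~\ref{p.local} and Theorem~\ref{t.mix}. We use two results on the KPZ scaling limit.

First, $\cS_u$ converges in law, locally uniformly, to the Airy sheet $\cS$ \cite{DOV,Wu}. In our normalization it satisfies \eqref{e.sheet}, with the same parabola.

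Second, suppose that $\fh$ is continuous and that $\fh(x)-\eps x^2$ is bounded above for every $\eps>0$. Then $y\mapsto\max_x[\fh(x)+\cS(x,y)]$ is \emph{Brownian on compacts} \cite[Theorem 1.2]{SV}. This means that its increments on each compact interval are absolutely continuous with respect to standard Brownian motion.

\subsection{Zooming in at the maximum}
Consider random pairs $(\fh,\fg)$ of continuous functions, normalized to vanish at $0$. We call a family of such pairs \emph{confining} if, for every $\eps>0$, the variables
\[
\sup_{x,y}\Big[\fh(x)+\fg(y)-\eps(x-y)^2+\frac{|x|^{1/3}+|y|^{1/3}}\eps\Big]\quad\text{and}\quad\sup_x\big[\fh(x)\vee\fg(x)-\eps x^2\big]
\]
are tight. Let $z$ be the maximizer of $\fh+\fg$. The \emph{zoom at scale $r$} is the pair
\[
r^{-1/2}\big(\fh(z+r\,\cdot)-\fh(z),\ \fg(z+r\,\cdot)-\fg(z)\big).
\]
Let $\mathcal V$ be $\sqrt2$ times a two-sided Brownian motion, independent of $\B$. Put
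\[
\fh_*=\tfrac12(\mathcal V-\B),\qquad\fg_*=\tfrac12(-\mathcal V-\B).
\]

\begin{lemma}\label{l.zoom}
Let $(\fh_n,\fg_n)$ be confining. Suppose that on each compact interval it converges in total variation to a pair of independent processes that are Brownian on compacts. If $r_n\to0$, then the zooms at scale $r_n$ are confining and converge in law to $(\fh_*,\fg_*)$.
\end{lemma}

\begin{proof}
Take first two independent Brownian motions on $[-L,L]$. Their sum and difference are independent. Given the location of its maximum, the sum seen from that maximum is absolutely continuous with respect to $-\B$; see \cite[Section 2]{DSV}. The pair $(\mathcal V,\B)$ is scale invariant and has a trivial germ $\sigma$-field. So its zooms are asymptotically independent of any integrable density. This gives convergence for every absolutely continuous law, and then for our sequence, on the event that $z\in(-L,L)$. By confinement, that event is likely for large $L$.

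With a random constant $C$ we have $\B(x)\ge|x|^{2/5}-C$, and both $\fh_*$ and $\fg_*$ have increments between $x$ and $y$ bounded by $C(1+|x-y|)(1+|x|)^{1/10}$. By absolute continuity, the zooms satisfy these bounds with tight constants inside the image of $[-L,L]$. This implies the two bounds of confinement there.

If $|x|\vee|y|>L$ and $L$ is large, then with high probability
\[
\fh_n(x)+\fg_n(y)-\max(\fh_n+\fg_n)\le(x-y)^2-\tfrac12\big(|x|^{1/3}+|y|^{1/3}\big).
\]
Zooming multiplies the first term on the right by $r_n^{3/2}$, and the second by a factor of order $r_n^{-1/6}$. This gives the first bound of confinement outside the window. The second follows in the same way from $\fh_n\vee\fg_n\le C+x^2$.
\end{proof}

\begin{lemma}\label{l.bessel}
Let $g$ be a two-sided Brownian motion independent of $h_t$. If $t\to\infty$ and $1\le r=o(t^{2/3})$, then the zooms of $(h_t,g)$ at scale $r$ are confining and converge in law to $(\fh_*,\fg_*)$.
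\end{lemma}

\begin{proof}
The pair $(\cS_t(0,\cdot),\,t^{-1/3}g(t^{2/3}\cdot))$ is confining by \eqref{e.sheet}. By Lemma~\ref{l.zoom}, it suffices to show that $\cS_t(0,\cdot)$ converges in total variation on $[-L,L]$ to a process that is Brownian on compacts.

This function is the top curve $\mathcal H_1$ of the scaled KPZ line ensemble \cite{CH}, which converges in law to the Airy line ensemble \cite{QS,Wu2}. Given the second curve $\mathcal H_2$ and the values $\mathcal H_1(\pm2L)$, the top curve on $[-2L,2L]$ is a Brownian bridge reweighted by
\[
\exp\Big\{-t^{2/3}\int_{-2L}^{2L}e^{t^{1/3}(\mathcal H_2-\mathcal H_1)}\Big\}.
\]
Couple the conditioning data so that they converge almost surely. For almost every bridge, the weight tends to the indicator of staying above the second Airy line, an event of positive probability. By Scheff\'e's lemma, the conditional law of $\mathcal H_1$ minus its affine interpolation converges in total variation. The affine part converges too. By the Cameron--Martin theorem, a small affine shift changes the limiting law on $[-L,L]$ little in total variation.
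\end{proof}

Taking $r=1$ shows that $\rho_t$, centered at its maximizer $z$, converges in law in $L^1(\R)$ to $e^{-\B}/\int e^{-\B}$. This is the analogue for our model of the theorem of \cite{DZ}. In particular $q_t\to q$, and $B_t-z$ is tight.

\subsection{The picture around the polymer}
Let $u,s,t,f,c$ be as in Theorem~\ref{t.mix}, and put $W=u^{2/3}$. We first show that the distant past does not feel moves of order $W$.

\begin{lemma}\label{l.forget}
Suppose $c+u^{9/8}\le s\le u^2$. Let $t_0=s-Ku$ and $r=K'W$, with $K,K'$ fixed. Let $g$ be a Brownian motion independent of $\xi$ on $[0,t_0]$, and let $z$ maximize $h_{t_0}+g$. Let $\bar f(x)$ be the quenched mean of $f$ along the backward path from $(t_0,x)$. Then $\sup_{|x-z|\le r}|\bar f(x)-\bar f(z)|\to0$ in probability.
\end{lemma}

\begin{proof}
We may take $g=g_{t_0}$. Let $\nu(x,x')$ be the quenched probability that independent backward paths from $(t_0,x)$ and $(t_0,x')$ do not meet during $[c,t_0]$. It is the absolute value of the mean sign of their difference at time $c$, so it increases with the interval $[x,x']$. By exchanges,
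\[
|\bar f(x)-\bar f(x')|\le2\nu(x,x'),\qquad|\nu(x,x')-\nu(x'',x')|\le2\nu(x,x'').
\]
It suffices to show that $\nu(z-r,z+r)\to0$ in probability.

Let $\psi_j$ be the tent function of height $1$ on $[(j-1)r,(j+1)r]$. Let $\rho^{j,a}\propto e^{a\psi_j}\rho_{t_0}$ be the tilted density, and define
\begin{align*}
F_j(a)&=\iint\nu(x,x')\,\rho^{j,a}(x)\rho_{t_0}(x')\,dx\,dx',\\
V_j(a)&=\iint\psi_j(x)\,\nu(x,x')\,\rho^{j,a}(x)\rho^{j,a}(x')\,dx\,dx' .
\end{align*}
Then $|F_j'|\le2V_j$, and $F_j(0)$ does not depend on $j$. Also
\[
\EE F_j(0)=\sum_j\EE V_j(0)=\tau(c,t_0)=O(u^{-3/8}).
\]
Tilting amounts to replacing $g$ by $g+a\psi_j$. So for $0\le a\le L\sqrt r$, the Cameron--Martin theorem and H\"older's inequality give $\EE V_j(a)\le C_L(\EE V_j(0))^{0.99}$. Hence
\[
\EE\max_{|j|\le u^2}F_j(L\sqrt r)\le\tau(c,t_0)+C_L\sqrt r\,u^{0.02}\,\tau(c,t_0)^{0.99}\to0 .
\]

Choose $j_\pm$ with $\pm(j_\pm r-z)\in[2r,3r]$. With high probability $|j_\pm|\le u^2$. By Lemma~\ref{l.bessel}, if $L$ is large, then with high probability each $\rho^{j_\pm,L\sqrt r}$ gives mass at least $1/2$ to the support of $\psi_{j_\pm}$. On this event,
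\[
\tfrac14\,\nu(z-r,z+r)\le F_{j_-}(L\sqrt r)+2F_{j_+}(L\sqrt r).\qedhere
\]
\end{proof}

Let $B^x_s$ be the position at time $s$ of a backward path from $(t,B_t+Wx)$. We realize it for all $x$ at once by applying the quantile function to one independent uniform variable, so that it is nondecreasing in $x$. The \emph{local picture} is
\[
\Pi=(\Pi_1,\Pi_2,\Pi_3)=\Big(\frac{B_t-B_s}W,\ \ \frac{g_t(B_t+W\cdot)-g_t(B_t)}{\sqrt W},\ \ \frac{B^{\,\cdot}_s-B_s}W\Big).
\]
We use locally uniform convergence for $\Pi_2$ and local convergence in measure for $\Pi_3$.

To describe the limit, let $\cS$ be independent of $(\fh_*,\fg_*)$, and let $(x_*,y_*)$ maximize $\fh_*(x)+\cS(x,y)+\fg_*(y)$. This maximizer is almost surely unique \cite[Theorem 1.1]{DSV}. Let $a(y)$ maximize $\fh_*+\cS(\cdot,y)$. The function $a$ is nondecreasing, and it is uniquely defined for all but countably many $y$. By uniqueness of the maximizer, it is continuous at $y_*$, with $a(y_*)=x_*$. Put
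\[
\Pi_*=\big(y_*-x_*,\ \ \fg_*(y_*+\cdot)-\fg_*(y_*),\ \ a(y_*+\cdot)-x_*\big).
\]

\begin{proposition}\label{p.picture}
For every bounded continuous function $G$, we have $\E[fG(\Pi)]-\E f\cdot\EE G(\Pi_*)\to0$.
\end{proposition}

\begin{proof}
We use the following form of Laplace's principle. Suppose that a confining family of pairs converges, and join the two functions by finitely many independent convergent sheets that satisfy \eqref{e.sheet}. The parabolas and the confinement dominate the error term in \eqref{e.sheet}. So the maximizers are tight, and so are the Gibbs measures at inverse temperatures tending to infinity. Both converge to the limiting maximizers wherever these are unique. The same holds when one endpoint is fixed.

Fix $K$ and put $v=Ku$. Let $\G$ be generated by $\xi$ on $[0,s-v]$ and by $g_{t+v}$, and let $z$ maximize $h_{s-v}+g_{t+v}$. By Lemma~\ref{l.bessel}, the zoom of this pair at scale $v^{2/3}$ is confining and converges to $(\fh_*,\fg_*)$. The three sheets over $[s-v,s]$, $[s,t]$ and $[t,t+v]$, centered at $z$, are independent of $\G$ and of each other. Rescaled by $v$, they converge to independent Airy sheets $\cS',\cS^K,\cS''$ of durations $1,1/K,1$. Put
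\[
\fh_1(x)=\max_{x'}[\fh_*(x')+\cS'(x',x)],\qquad\fg_1(y)=\max_{y'}[\cS''(y,y')+\fg_*(y')].
\]
Given $(\fh_*,\fg_*)$, these functions are independent and Brownian on compacts. Therefore $\fh_1(x)+\cS^K(x,y)+\fg_1(y)$ has a unique maximizer. By Laplace's principle, $v^{-2/3}(B_{s-v}-z)$ is tight, and
\[
\E[G(\Pi)\mid\G]\Rightarrow e_K(\fh_*,\fg_*).
\]
Here $e_K$ is the conditional mean of $G$ at the picture built like $\Pi_*$ from $(\fh_1,\cS^K,\fg_1)$, viewed at scale $K^{-2/3}$.

Now fix $(\fh_*,\fg_*)$. The law of $(\fh_1,\fg_1)$ does not depend on $K$, and this pair is confining by \eqref{e.sheet}. By Lemma~\ref{l.zoom}, its zoom at scale $K^{-2/3}$ is confining and converges to a copy of $(\fh_*,\fg_*)$. At that scale, $\cS^K$ centered at the maximizer is an independent standard Airy sheet. Laplace's principle gives $e_K\to\EE G(\Pi_*)$ almost surely as $K\to\infty$. Thus
\begin{equation}\label{e.condlim}
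\lim_{K\to\infty}\limsup_{u\to\infty}\E\big|\E[G(\Pi)\mid\G]-\EE G(\Pi_*)\big|=0 .
\end{equation}
This settles the case $f\equiv1$.

In the other case, the Markov property gives $\E[fG(\Pi)]=\E[\bar f(B_{s-v})G(\Pi)]$. By Lemma~\ref{l.forget} with $g=g_{t+v}$, we may replace $\bar f(B_{s-v})$ by $\bar f(z)$, both here and in $\E f$. Since $\bar f(z)$ is $\G$-measurable, \eqref{e.condlim} completes the proof.
\end{proof}

Proposition~\ref{p.local} follows. We have already shown that $q_t\to q$. The tightness is that of $\Pi_1$. The last claim follows from the monotonicity of $\Pi_3$ and the continuity of $a$ at $y_*$.

\subsection{Proof of Theorem~\ref{t.mix}}
The idea is to turn the rare event $\N[s,t]$ into a function of the typical picture $\Pi$, using \eqref{e.IBP}.

Let $0<\delta<1/4$. Let $\vartheta$ be an odd, nondecreasing, Lipschitz function that vanishes on $[-\delta,\delta]$ and equals $\sgn$ outside $[-2\delta,2\delta]$. Let $\vartheta_1$ be $\vartheta$ times an even, compactly supported Lipschitz cutoff that equals $1$ on $[-1/\delta,1/\delta]$. Define
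\[
\tau^\delta_f=\E\big[f\,\vartheta(X_s/W)\,\vartheta_1(X_t/W)\big].
\]
By an exchange of futures, only the event $\N[s,t]$ contributes. On that event $0\le\vartheta\vartheta_1\le1$. Hence
\begin{equation}\label{e.compare}
\big|\E[f;\N[s,t]]-\tau_f^\delta\big|\le\tau(s,t)-\tau^\delta_1 .
\end{equation}

\emph{Step 1: $u^{1/3}\tau^\delta_f-\kappa_\delta\E f\to0$ for some constant $\kappa_\delta$.} Let $\psi(x)$ be $\vartheta_1(x)\vartheta(\Pi_3(x))$, averaged over the auxiliary uniform variable. This function is $\F_t$-measurable, and $\tau^\delta_f=\E[f\psi(X_t/W)]$.

Let $k_\eta$ be a smooth even probability density on $[-\eta,\eta]$, with $\eta<\delta/2$. Let $B^\pm$ be backward paths from $(t,B^2_t\pm\eta W)$. Since $\Pi_3$ is monotone,
\[
\E\big|(\psi*k_\eta-\psi)(X_t/W)\big|\le C_\delta\,\E\big[\eta+\min(1,|B^+_s-B^-_s|/W);\ |X_t|>\delta W/2\big].
\]
Apply \eqref{e.cont} and Proposition~\ref{p.local} to the second replica. They show that the right side is $o(u^{-1/3})$ as $u\to\infty$ and then $\eta\to0$.

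Since $(\psi*k_\eta)(0)=0$, formula \eqref{e.IBP} with $n=1$ gives
\[
u^{1/3}\,\E\big[f\,(\psi*k_\eta)(X_t/W)\big]=\E[fG(\Pi)],\qquad G(\Pi)=\int\vartheta_1(x)\,\vartheta(\Pi_3(x))\,(k_\eta''*\Pi_2)(x)\,dx .
\]
The function $G$ is continuous, and $G(\Pi)$ is bounded in $L^2$ by \eqref{e.osc}. So Proposition~\ref{p.picture} applies. Letting $\eta\to0$ proves the claim, with $\kappa_\delta=\lim_{\eta\to0}\EE G(\Pi_*)$. This limit exists by the error bound above with $f\equiv1$.

\emph{Step 2: removing $\delta$.} Let $\kappa^-\le\kappa^+<\infty$ be the lower and upper limits of $u^{1/3}\tau(s,s+u)$. By \eqref{e.compare}, $\kappa_\delta\le\kappa^-$.

Let $0<\eps<1$. On $\N[s,t+\eps u]$ we have $\vartheta\vartheta_1=1$ unless $|X_s|\le2\delta W$, or $|X_t|\le2\delta W$, or $|X_t|>W/\delta$. By \eqref{e.narrow} and \eqref{e.cont},
\[
\tau(s,t+\eps u)\le\tau_1^\delta+C\delta^{1/4}\eps^{-1/2}u^{-1/3}.
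\]
Hence $(1+\eps)^{-1/3}\kappa^+\le\kappa_\delta+C\delta^{1/4}\eps^{-1/2}$. It follows that $\kappa^-=\kappa^+=\lim_{\delta\to0}\kappa_\delta$. Call this number $\kappa$. Step 1 and \eqref{e.compare} now give the limit in the theorem.

\emph{Step 3: $\kappa>0$.} Let $1\ll r\ll t^{2/3}$. By \eqref{e.chi}, \eqref{e.osc} and Lemma~\ref{l.bessel},
\[
\sqrt r\,\E\chi_r(X_t)\to-\EE[\fg_*(1)+\fg_*(-1)]=\EE\B(1)>0 .
\]
Since $\one_{\{|x|>r\}}\ge\chi_{4r}(x)-\frac14\chi_r(x)$, we get $\Pb(|X_t|>r)\ge c_0r^{-1/2}$ for some $c_0>0$.

Take $u=\eps r^{3/2}$ and $s=t-u$. If $|X_t|>r$ and $X_sX_t\le0$, then one of the two replicas moves by more than $r/2$ between $s$ and $t$. By Proposition~\ref{p.local} and \eqref{e.cont}, we can fix $\eps$ so small that this event eventually has probability at most $c_0r^{-1/2}/4$. An exchange of pasts then gives
\[
\tau(s,t)\ge\E\big[\sgn(X_sX_t);\,|X_t|>r\big]\ge\tfrac12c_0r^{-1/2}=\tfrac12c_0\eps^{1/3}u^{-1/3}.
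\]
So $\kappa>0$. \qed

\section{Further discussion}\label{s.disc}

The two overlaps behave differently for a simple reason. When the horizon moves with $t$, as in \cite{GK}, fresh noise keeps changing the free energy difference between two competing valleys, and a tie is quickly broken. Under a single Gibbs measure, the weights of the two branches are fixed for the whole life of a droplet.

We used the Brownian terminal condition in \eqref{e.IBP} and in Lemma~\ref{l.dual}. We expect Theorem~\ref{t.main} to hold, with the same constants, for a free or a pinned endpoint, and also with $R$ replaced by a Dirac mass. We have not proved these versions. The constant $\kappa$ is determined by the Airy sheet and the pair $(\fh_*,\fg_*)$, and we do not know a closed formula for it.

For smooth noise, Theorem~\ref{t.smooth} is a statement in $L^1$ only, and it does not by itself exclude convergence in distribution on the scale $\sqrt T$. Lemma~\ref{l.GG} holds in any dimension, but our estimates on droplets use the ordering of paths on the line and the explicit stationary measures. Suppose that the free energy fluctuates on the scale $T^\chi$ with $0<\chi<1$. The droplet picture then suggests that $\sO_T$ has $(1+\chi)$-stable fluctuations of order $T^{1/(1+\chi)}$. Proving this for any model in dimension $d\ge2$ is open.

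\end{document}
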